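# The geodesic networks of the Brownian sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** The geodesic network between two points is the union of all geodesics that join them. We prove that, up to reversal, exactly 27 directed graphs occur as geodesic networks in the Brownian sphere, and we compute the Hausdorff dimension of the set of endpoints for each of them. The list is the one found by Dauvergne in the directed landscape. The main difficulty is a further graph, which is critical for dimension estimates. We exclude it by proving that the set of all points from which four disjoint geodesics emanate, which is known to have dimension one, has zero length. The proof combines the spatial Markov property of hulls with explicit modifications of the metric.

## 1. Introduction

The Brownian sphere $(\mathbb S,D)$ is the scaling limit of large random planar maps [13, 19]. Much of what is known about it comes from cutting it along geodesics or hull boundaries, and using the independence of the pieces given their boundary sizes. Spatial Markov properties of this kind are the subject of the work of Le Gall and Riera [17], continued in [18, 23]. In this paper, we use the Markov property of hulls to determine all the ways in which two points of $\mathbb S$ can be joined by shortest paths. Two typical points are joined by a single geodesic, but exceptional pairs are joined by several, which may split and merge. The union of all geodesics from $p$ to $q$, viewed as a directed graph, is called the *network* from $p$ to $q$.

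Let us describe the answer. Consider a finite planar directed graph $G$ without directed cycles, with a single source $p$ and a single sink $q$. We call $G$ *admissible* if the following hold:

- all other vertices have degree three;
- these vertices induce a forest, that is, a graph with no undirected cycle;
- the degrees $I$ of $p$ and $J$ of $q$ are at most three.

Write $T$ for the number of components of the topological space $G\setminus\{p,q\}$. Our main result (Theorem 15) states that, almost surely, the networks of $\mathbb S$ are exactly the admissible graphs, and that the set of pairs with network $G$ has Hausdorff dimension
$$11-2I-2J+T.$$
Up to reversing all edges there are 27 admissible graphs, distributed as follows.

| $(I,J,T)$ | 1,1,1 | 1,2,1 | 1,3,1 | 2,2,1 | 2,3,1 | 3,3,1 | 2,2,2 | 2,3,2 | 3,3,2 | 3,3,3 |
|---|---|---|---|---|---|---|---|---|---|---|
| graphs | 1 | 1 | 1 | 2 | 5 | 11 | 1 | 1 | 3 | 1 |
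| dimension | 8 | 6 | 4 | 4 | 2 | 0 | 5 | 3 | 1 | 2 |

The hardest part is to exclude $I=4$. There is a graph with $(I,J,T)=(4,3,3)$, made of three disjoint branches, one of which is forked at $p$. For this graph the preceding formula gives $0$, so dimension estimates cannot decide whether it occurs. Call $p$ a *$k$-star* if there are $k$ geodesics from $p$, its *arms*, that are disjoint except at $p$. The set of $4$-stars has dimension one [15, 20]. We prove that its one-dimensional Hausdorff measure vanishes (Theorem 11), and this excludes the critical graph. By contrast, the set of $3$-stars has positive measure in its own dimension two (see Lemma 6).

We now turn to earlier work. Le Gall [12] described all geodesics to a typical point. Angel, Kolesnik and Miermont [2] found the networks in which all geodesics share a common segment, together with their dimensions. Miller and Qian [20] proved a strong form of the confluence of geodesics, showed that only finitely many networks can occur, and gave the upper bounds on dimensions that we use. They also found the dimension of the set of pairs joined by exactly $k$ geodesics, for $k\le9$. Their results leave open which of the remaining candidates occur, and whether the bounds are sharp. Dauvergne [5] solved the corresponding problem in the directed landscape, where the same 27 graphs occur with different dimensions. Our formulation of the list is his. For Liouville quantum gravity metrics with other parameters, see [9].

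The proof of Theorem 11 has three steps. We first explore hulls from the outside in. At the times when their perimeter reaches $4^{-k}$, the unexplored hull is an independent scaled copy of a fixed object. A quantitative stability estimate for geodesics (Proposition 4) then shows that the $4$-stars with long arms have finite expected length. Counting slices, as in [15, 20], is not enough here, because the arms of a star need not be geodesics to a nearby typical point. Next, assuming that the length is positive, we build surfaces in which $N^2$ clusters of stars fit in a region only $N$ times larger than each cluster. Finally, the Markov property lets us transplant these surfaces to every small scale, which contradicts the density theorem for Hausdorff measures.

Several ideas are borrowed. That unbounded fluctuations force a Hausdorff measure to vanish is familiar for random recursive fractals [8]. Our gates play the role of the crossing configurations of [20]. Prescribing the geometry by adding a function to the underlying field is a standard technique, used for instance in [4, 10].

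The paper is organized as follows. Section 2 collects the results that we quote. Section 3 studies paths that are almost geodesics to a distinguished point. Section 4 explains how to build surfaces with prescribed geodesics. Section 5 deals with $4$-stars, and Section 6 with networks. The appendix counts the admissible graphs.

## 2. Preliminaries

Constants $c,C\in(0,\infty)$ may change from line to line. We write $\mathcal H^s$ for Hausdorff measure and $B(z,r)$ for closed balls.

### 2.1. Geodesics in the Brownian sphere

Let $\mathbb N$ be the Brownian snake excursion measure started from $0$, normalized as in [17]. Under $\mathbb N$, the genealogical tree and its labels $\ell$ code the Brownian sphere $(\mathbb S,D,\mathbf V)$. The metric $D$ is induced by the largest pseudo-metric bounded by $\ell_a+\ell_b-2\min\ell$, where the minimum is taken over either contour interval between $a$ and $b$. The space $\mathbb S$ is homeomorphic to the sphere [16], and $\mathbf V$ has full support. "Almost surely" refers to $\mathbb N$. By scaling, our theorems also hold for the sphere of unit volume.

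Let $y$ be the root and $x$ the point with minimal label. They are independent samples from the volume measure [12]. Setting $\mathbb M=\mathbf V(\mathbb S)^{-1}\mathbb N$, we thus have
$$\mathbb N[F(x)]=\mathbb M\Big[\int F(x')\,\mathbf V(dx')\Big]\tag{1}$$
whenever $F$ is a function of the space pointed at $y$ and of one further point.

The *depth* of $z$ is $h(z)=-\ell_z=D(x,y)-D(x,z)$. A geodesic ending at $x$ is called a *line*. The *excess* of a path from $z$ to $z'$ is its length minus $h(z')-h(z)$. It is nonnegative and additive, and it vanishes only for pieces of lines. A geodesic ending in $B(x,r)$ has excess at most $2r$. We write $\pi(a)$ for the first point of a path $\pi$ at depth $a$.

The following facts hold almost surely.

**(G1)** [12] The lines are the simple geodesics of the tree coding. A point starts several lines if and only if it is the image of a cut point of the tree, and such a point is never interior to a line. For $k=1,2,3$, the set of points that start exactly $k$ lines is nonempty and has dimension $6-2k$. These $k$ lines are initially disjoint.

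**(G2)** [20] Two points are joined by at most nine geodesics, and the interiors of two geodesics have a connected intersection. In particular, networks are finite graphs, and the segment between two interior points of a geodesic is the only geodesic between them. Moreover, let $\sigma$ be such a segment, and $\sigma'$ a closed segment in the interior of $\sigma$. Then every geodesic whose endpoints are close enough to those of $\sigma$ contains $\sigma'$.

**(G3)** [20, Theorem 1.5] In the network from $p$ to $q$, the other vertices have in-degree and out-degree at most two. Consider the pairs for which $p$ has degree $I$, $q$ has degree $J$, and $K$ other vertices have out-degree two. This set has dimension at most $11-2I-J-K$, and is empty if this number is negative.

By (G2), a short enough initial segment of a geodesic is the only geodesic between its endpoints. Otherwise the endpoints of the whole geodesic would be joined by infinitely many geodesics.

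### 2.2. Hulls and slices

For $0<a<h(x)$, the *hull* $H_a$ is the complement of the component of $y$ in $\{h<a\}$. Its boundary $C_a$ is a simple loop, parametrized by exit local time, with total length $Z_a$. Let $\mathcal F_a$ be generated by the snake truncated at $-a$. We use the following standard facts [14, 15, 21].

**(M1)** Given $\mathcal F_a$, the excursions of the snake below $-a$ form a Poisson measure with intensity $dt\,\mathbb N$ on $C_a$. Each excursion codes a *slice* of $H_a$, bounded by two lines issued from its root. These lines merge at depth $a+r$, where $r$ is the *reach* of the slice. Slices with reach greater than $r$ have intensity $3/(2r^2)$ per unit length.

The slices rooted in an arc of $C_a$ cut $C_{a'}$, $a'>a$, along an arc, which we say *descends* from the first one. Its length is a continuous-state branching process in $a'$, with mechanism $\sqrt{8/3}\,\lambda^{3/2}$. It is therefore a martingale without negative jumps. By approximation from above, all this also holds at stopping times.

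**(M2)** Lines issued from two points of $C_a$ have merged at depth $a+r$ if and only if one of the two arcs between them carries no slice with reach greater than $r$.

**(M3)** The distance between nearby points is computed by chains of pieces of lines that stay near these points. This is the argument of [17, Section 4.3]. Hence the lengths of paths in an open region are determined by the part of the snake that codes this region. This applies to $\mathbb S\setminus H_a$, to the *band* $\mathrm{Int}(H_a)\setminus H_{a'}$, to the part of a band between two lines, and to the complement of finitely many slices.

The *cylinder of perimeter $z$* is the hull $H_a$ given $Z_a=z$, with depths measured from its boundary, which we then call $C_0$. Multiplying distances by $\lambda$ multiplies perimeters by $\lambda^2$ and volumes by $\lambda^4$. We write $\mathbb P$ for the law of the cylinder of perimeter $1$, and set
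$$T_k=\inf\{a\ge0:Z_a=4^{-k}\}.$$
By (M1), the hull $H_{T_k}$ with distances multiplied by $2^k$ has law $\mathbb P$ and is independent of $\mathcal F_{T_k}$. We call this property *regeneration*.

### 2.3. Changing the metric

The Brownian sphere is the $\sqrt{8/3}$-Liouville quantum gravity sphere [22, 10]. More precisely, let $\phi$ be the sum of a Gaussian free field on $\widehat{\mathbb C}$, of suitable logarithmic singularities at $0,1,\infty$, and of an independent constant whose law is equivalent to Lebesgue measure [1, 3]. Then $\phi$ determines a length metric $D$ inducing the usual topology, and the law of $(\widehat{\mathbb C},D,\infty)$ is equivalent to that of $(\mathbb S,D,x)$. We pass freely between the two descriptions. The intrinsic metric of an open set $U$ is denoted by $D_U$.

Let $\mathcal P$ be the countable set of continuous functions, compactly supported in $\mathbb C\setminus\{0,1\}$, that are piecewise affine on a dyadic triangulation with rational values at its vertices. Write $D^f$ for the metric obtained by weighting lengths by $e^f$. We need three properties.

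**(L1)** For $f$ in the real span of $\mathcal P$, the laws of $D^f$ and $D$ are equivalent. This follows from Weyl scaling [6] and the Cameron–Martin theorem. Consequently, a property of $D$ has positive measure as soon as, with positive measure, it holds for $D^f$ for some $f\in\mathcal P$. By Fubini's theorem, it is also enough that there exist $f,\psi_1,\dots,\psi_r\in\mathcal P$ such that it holds for $D^{f+\sum t_j\psi_j}$, for a set of $t$ with positive Lebesgue measure.

**(L2)** Consider a property of $(V,D_V)$ that is unaffected by multiplying the metric by a constant. Suppose that it has positive measure for some square $V$ at positive distance from $0$ and $1$. Then almost surely every open set contains a square with this property. Indeed, modulo constants, the free field is invariant under translations and dilations, and its germ at a point is trivial.

**(L3)** Two boundary points of an open polygon can be joined inside it by a simple path of finite length that contains geodesic segments. This follows from the Hölder bound on intrinsic diameters of dyadic squares [6, Lemma 3.20].

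Let $U$ be a finite union of rational open squares. For every pair of rational points of $U$, select a $D_U$-geodesic between them if there is one. Let $M_U$ be the countable set of points at rational distances along these geodesics. It is determined by $D_U$. By (G2), it is dense in every geodesic segment contained in $U$.

**Lemma 1.** *Let $\mathcal N\subset\mathbb R^r$ be a Lebesgue null set determined by $D_U$. Let $L_1,\dots,L_r$ be signed sums of distances between points of $M_U\cup\{\infty\}$. Suppose that geodesics realizing these distances can be chosen so that, for each $j$, some point outside $\overline U$ lies on exactly one of them, and that this geodesic occurs once in $L_j$ and in no other sum. Almost surely, for all such sums, $(L_1,\dots,L_r)\notin\mathcal N$.*

*Proof.* There are countably many sums. Fix them, and fix nonnegative $\psi_1,\dots,\psi_r\in\mathcal P$ vanishing on $U$. Let $L(t)$ be the vector of sums for the metric $D^{\sum t_j\psi_j}$. The sets $M_U$ and $\mathcal N$ do not depend on $t$, and $L$ is locally Lipschitz.

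At a point of differentiability, the derivative of a distance with respect to $t_j$ is the integral of $\psi_j$ along any geodesic realizing it. Suppose that, for every $j$, the function $\psi_j$ is positive somewhere on the distinguished geodesic of $L_j$ and vanishes on the other geodesics. Then the derivative of $L$ is diagonal and invertible. By the area formula, the set of $t$ for which this happens and $L(t)\in\mathcal N$ is null. We conclude by (L1), since the $\psi_j$ range over a countable set. ∎

## 3. Paths with a small excess

In this section we work under $\mathbb P$.

### 3.1. Four lines

Let $W_n$ be the event that the lines issued from $C_0$ meet $C_{T_n}$ in at least four points. Let $W_n^\theta$ be the event that four of these points are at mutual distances at least $\theta4^{-n}$ along $C_{T_n}$.

**Lemma 2.** *There is $\theta>0$ such that $c\,8^{-n}\le\mathbb P(W^\theta_n)\le\mathbb P(W_n)\le C\,8^{-n}$.*

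*Proof.* The reaches of the slices on $C_0$ form a Poisson process with intensity $3r^{-3}dr$. Hence, for $\lambda\le1$, the event $Y(\lambda)$ that the four largest reaches differ by at most $\lambda$ has probability of order $\lambda^3$. Given $\mathcal F_{T_n}$, all slices on $C_{T_n}$ have reach at most $2^{-n}$ with probability $e^{-3/2}$. Together with $W_n$, this implies $Y(2^{-n})$. The upper bound follows.

On $Y(\kappa2^{-n})\setminus W_n$, let $m<n$ be the last index for which $W_m$ holds. Then all slices on $C_{T_{m+1}}$ have reach at most $\kappa2^{-n}$. So this event has probability at most
$$\sum_{m<n}C8^{-m}\exp(-c\,4^{n-m}/\kappa^2)\le C8^{-n}e^{-c/\kappa^2}.$$
Taking $\kappa$ small gives $\mathbb P(W_n)\ge c8^{-n}$.

Finally, outside $W_n^\theta$, the lines from $C_0$ meet $C_{T_n}$ within three arcs of length $2\theta4^{-n}$. Then $W_{n+1}$ requires one of these arcs to carry a slice that reaches depth $T_{n+1}$. The conditional probability of this tends to $0$ with $\theta$, uniformly in $n$. Thus $\mathbb P(W_{n+1})\le\mathbb P(W_n^\theta)+o_\theta(1)\,\mathbb P(W_n)$, which completes the proof. ∎

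### 3.2. Strips

A *strip* is a Poisson collection of slices rooted on $\mathbb R$. By (M3), the part of it below a bounded interval has the same law as the part of a cylinder below an arc of the same length. So (G1) and (G2) apply to it. The paths in the next lemma stay inside the strip after their starting point.

**Lemma 3.** *(i) For $b\in[9/10,1]$, there is a random interval $R\supset[0,1]$, determined by the band of depth $b$, with the following properties. Its length has an exponential tail, and the arc that descends from it at depth $b$ has finite mean length. Every path of length at most $2$, started in $[0,1]$ and stopped at depth $b$, stays between the lines issued from the ends of $R$.*

*(ii) For every integer $m\ge10$ there is $e_0\in(0,1/4)$ such that the following holds. The endpoints at depth $1-1/m$ of the paths from $[0,1]$ with excess at most $e_0$ are covered by a random number of arcs of length $m^{-2}$, and this number has mean at most $3$.*

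*(iii) Let $\gamma$ be the line from $0$. There are $\beta,A>0$ and an event of probability at least $1/2$, determined by the slices rooted in $[-A,A]$ and truncated at depth $1$, on which every geodesic from $B(\gamma(2/5),\beta)$ to $B(\gamma(3/5),\beta)$ passes through $\gamma(1/2)$.*

*Proof.* (i) The lines from the integers cut the band into independent, identically distributed blocks. The cost of a block is the infimum of the lengths of paths that cross it from one side to the other. By (M2), it is positive if the block contains a slice with reach greater than $2$. Extend $[0,1]$ on each side until the accumulated cost exceeds $2$. The numbers of blocks added are stopping times with exponential tails. Wald's identity gives the assertion about the mean length.

(ii) By (i), the covering number is bounded by an integrable variable, uniformly in $e_0\le1$. By compactness, as $e_0\to0$ the endpoints accumulate only at endpoints of lines from $[0,1]$. By (M2), the mean number of these is $1+\frac32(1-1/m)^{-2}<3$. We conclude by dominated convergence.

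(iii) By (G2), the required property holds with probability tending to $1$ as $\beta\to0$. For small $\beta$, the geodesics in question have length less than $1/2$ and stay at depths in $(0,1)$. By the argument for (i), they cannot reach the lines from $\pm A$, with high probability when $A$ is large. On this event, (M3) applies. ∎

### 3.3. The key technical result

A *crossing* of a band is a path from its upper to its lower boundary that otherwise stays in the band. It is *geodesic* if it is a geodesic for the intrinsic metric of the band. Let $\mathcal G(\varepsilon)$ be the event that $T_{j+1}-T_j>\varepsilon$ for $j=0,1,2$, and that all crossings $\pi,\pi'$ from $C_0$ to $C_{T_3}$ with excess at most $\varepsilon$ satisfy the following:

- **(a)** any lines issued from $\pi(T_1)$ and $\pi(T_2)$ have merged at depth $T_3$;
- **(b)** if $\pi$ and $\pi'$ are geodesic, and lines issued from $\pi(T_1)$ and $\pi'(T_1)$ have merged at depth $T_2$, then $\pi$ and $\pi'$ intersect.

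This event is determined by $\mathcal F_{T_3}$.

**Proposition 4.** *We have $\mathbb P(\mathcal G(\varepsilon)^c)\le C\varepsilon^c$.*

*Proof.* Let $\kappa=1/100$. Choose an integer $m$ with $m^\kappa\ge3$, take $e_0$ from Lemma 3, and set $s=\varepsilon/e_0$. We may assume that $\varepsilon$ is small. Outside an event of probability at most $C\varepsilon^c$, we have $T_3<\varepsilon^{-\kappa}$ and $T_{j+1}-T_j>3\varepsilon^\kappa$ for $j=0,1,2$. This follows from (M1) and Doob's inequality, since $\mathbb E|Z_t-1|\le Ct^{2/3}$. We assume these bounds throughout.

*Step 1: clean paths.* Consider a grid of depths with mesh $s$. Call a path *clean* if it visits each grid depth at most once. The set of depths that a path visits more than once has Lebesgue measure at most its excess. So two given paths with excess at most $\varepsilon$ are both clean for at least half of the translates of the grid. By Fubini's theorem, it suffices to bound, for a fixed grid, the probability that clean paths violate (a) or (b).

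A clean crossing meets $C_a$ exactly once for each grid depth $a\le T_3$. It is therefore a concatenation of crossings of the bands between grid depths, to which (M1) and (M3) apply successively.

*Step 2: clean paths arrive at few places.* Fix a grid depth $a\ge2\varepsilon^\kappa$. Set $h_j=s\,m^{n-j}$ for $0\le j\le n$, where $n$ is such that $\varepsilon^\kappa/m<h_0\le\varepsilon^\kappa$. Cover $C_{a-h_0}$ by arcs of length $h_0^2$. The mean number of arcs needed is at most $C\varepsilon^{-2\kappa}$.

Given the arcs of length $h_j^2$ on $C_{a-h_j}$, apply Lemma 3(ii), scaled by $h_j$, to each of them. Since $\varepsilon/h_j\le e_0$, this produces arcs of length $h_{j+1}^2$ on $C_{a-h_{j+1}}$ that contain the positions of all clean paths from $C_0$ with excess at most $\varepsilon$. The mean number of arcs is multiplied by at most $3$.

The comparison with a strip is legitimate. Before $T_3$ the perimeter is at least $4^{-3}$, whereas $h_j^2\varepsilon^{-\kappa}\le\varepsilon^\kappa$. We discard the event that one of the intervals $R$ consists of more than $\varepsilon^{-\kappa}$ blocks, whose probability is smaller than any power of $\varepsilon$.

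We end with arcs of length $s^2$ on $C_{a-s}$, whose mean number is at most $C\varepsilon^{-2\kappa}3^n\le C\varepsilon^{-3\kappa}$. By Lemma 3(i), the paths with excess at most $\varepsilon$ that cross the last band from one of these arcs end in a single $\mathcal F_a$-measurable arc of $C_a$, of mean length at most $Cs^2$. Call the latter arcs *landing arcs*. By (M1), the probability that some landing arc, at some grid depth $a\le T_3$, carries a slice with reach greater than $\varepsilon^{1/4}$ is at most
$$C\varepsilon^{-1-\kappa}\cdot\varepsilon^{-3\kappa}s^2\cdot\varepsilon^{-1/2}\le C\varepsilon^{1/2-4\kappa}.$$
We discard this event as well.

*Step 3: proof of (a).* Let $\pi$ be a clean crossing with excess at most $\varepsilon$. Let $a_0$ be the first grid depth above $2\varepsilon^\kappa$, and $\gamma_\pi$ a line issued from $\pi(a_0)$. For a grid depth $a>a_0$, any line from $\pi(a-s)$ meets $C_a$ in the same landing arc as $\pi$. By (M2) and induction, every line from $\pi(a)$ has merged with $\gamma_\pi$ at depth $a+\varepsilon^{1/4}$.

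Now let $z$ be a point of $\pi$ with depth in $[T_1,T_2+\varepsilon^\kappa]$. The path that follows $\pi$ up to $z$ and then a line from $z$ is again clean, so the same conclusion applies to it. Thus
$$\text{every line from }z\text{ has merged with }\gamma_\pi\text{ at depth }h(z)+2\varepsilon^{1/4}.\tag{2}$$
This proves (a).

*Step 4: proof of (b).* Under the assumption of (b), $\gamma_\pi$ and $\gamma_{\pi'}$ coincide with a common line $\gamma$ from depth $T_2$ on. By (2), every point $z$ of $\pi$ or $\pi'$ with depth in $[T_2,T_2+\varepsilon^\kappa]$ is within distance $4\varepsilon^{1/4}$ of $\gamma(h(z))$.

The point $\gamma(T_2)$ belongs to the $\mathcal F_{T_2}$-measurable set of points of $C_{T_2}$ reached by lines from $C_{T_1}$. By (M2), the mean size of this set is at most $C\varepsilon^{-2\kappa}$. For each of its points, apply Lemma 3(iii), scaled by $\varepsilon^{1/5}$, along the line from that point, in the successive bands of depth $\varepsilon^{1/5}$ between $T_2$ and $T_2+\varepsilon^\kappa$. Each trial succeeds with conditional probability at least $1/2$. So, outside an event whose probability is smaller than any power of $\varepsilon$, each of these lines has a successful trial.

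Short pieces of $\pi$ and $\pi'$ at these depths are geodesics of $\mathbb S$, and $4\varepsilon^{1/4}\le\beta\varepsilon^{1/5}$. Hence $\pi$ and $\pi'$ pass through the same point of $\gamma$. ∎

Write $\mathcal G_k(\varepsilon)$ for the event $\mathcal G(2^k\varepsilon)$ applied to the rescaled hull $H_{T_k}$. Let $\pi$ be a path from $C_0$ with excess at most $\varepsilon$. On $\mathcal G_k(\varepsilon)$, its last visit to $C_{T_k}$ precedes its first visit to $C_{T_{k+1}}$, and (a) and (b) apply to its part after that last visit. By induction, on $\mathcal G_0(\varepsilon)\cap\dots\cap\mathcal G_{k-2}(\varepsilon)$,
$$\text{lines issued from }\pi(T_1)\text{ and }\pi(T_k)\text{ have merged at depth }T_{k+1},\tag{3}$$
provided that $\pi$ reaches that depth.

### 3.4. Four disjoint geodesics

Let $U_n$ be the event that there are four disjoint geodesic crossings from $C_0$ to $C_{T_n}$, each with excess at most $2^{-n}$. By convention $U_0$ always holds.

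**Proposition 5.** *We have $\mathbb P(U_n)\le C\,8^{-n}$.*

*Proof.* Suppose that $U_n$ holds, together with $\mathcal G_j(2^{-n})$ for all $j<k$, where $1\le k\le n-2$. Property (b) for the index $k-1$ shows that the lines issued from the four crossings at depth $T_k$ are distinct at depth $T_{k+1}$. By (3), so are the lines issued from them at depth $T_1$. In particular, the lines from $C_{T_1}$ meet $C_{T_k}$ in at least four points. This last event belongs to $\mathcal F_{T_k}$, and has probability at most $C8^{-k}$ by Lemma 2.

We decompose according to the first $k\le n-3$ for which $\mathcal G_k(2^{-n})$ fails, if there is one. Note that $U_n$ implies $U_{n-k-3}$ for the rescaled hull $H_{T_{k+3}}$. Regeneration and Proposition 4 give
$$\mathbb P(U_n)\le C8^{-n}+\sum_{k\le n-3}C8^{-k}\,2^{-c(n-k)}\,\mathbb P(U_{n-k-3}).$$
So $v_n=8^n\mathbb P(U_n)$ satisfies $v_n\le C+C\sum_{j<n}2^{-cj}v_j$. It is bounded by Gronwall's lemma. ∎

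## 4. Surfaces with prescribed geodesics

We now use the description of Section 2.3. Our surfaces are made of rooms, which contain stars, and of wires that connect the rooms.

### 4.1. Rooms

A *$k$-room* consists of the following data:

- an open square $Q$ and a $k$-star $p_0\in Q$, with arms $\alpha_1,\dots,\alpha_k$ stopped when they reach $\partial Q$;
- an interior point $m_i$ of each $\alpha_i$;
- a closed metric neighborhood $K\subset Q$ of a union of initial parts of the arms, which does not meet any $\alpha_i$ at $m_i$ or beyond;
- a set $A$ whose closure lies in the interior of $K$.

We require that, for every $p\in A$, the geodesics from $p$ to $m_1,\dots,m_k$ be unique, disjoint except at $p$, and contained in $K\cup\bigcup_i\alpha_i$. The *size* of the room is the intrinsic diameter of this union. We set
$$\Psi(p)=(D(p,m_i))_{1\le i\le k}\in\mathbb R^k/\mathbb R,$$
where vectors are taken modulo constants.

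**Lemma 6.** *(i) Suppose that the set of $4$-stars has positive length with positive measure. Then there is $c_0>0$ such that almost surely every open set contains a $4$-room for which $\mathcal H^1(A)$ is at least $c_0$ times the size.*

*(ii) Let $k\in\{1,2\}$ and $s<6-2k$, or let $k=3$ and $s=0$. Almost surely, every open set contains a $k$-room for which the set*
$$\Lambda=\{\delta\in\mathbb R^k/\mathbb R:\ \mathcal H^s(A\cap\Psi^{-1}(\delta))>0\}$$
*has positive Lebesgue measure. For $k=1$ this means that $\mathcal H^s(A)>0$.*

*Proof.* Let $Q\subset U$ be rational squares with $D(Q,\partial U)>\operatorname{diam}Q$, and let $m_i^-,m_i\in M_U$. Let $S$ be the set of $k$-stars $p\in Q$ with arms to $\partial Q$ such that the $i$-th arm passes through $m_i^-$ and then $m_i$, and is the only geodesic from $p$ to $m_i$. There are countably many such sets $S$, and each is determined by $D_U$. By the last remark of Section 2.1, every $k$-star other than $\infty$ belongs to one of them, and $U$ can be any rational square containing that star.

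Let $p_0\in S$, and let $K$ be a thin neighborhood of its arms up to the points $m_i^-$. By compactness and uniqueness, the geodesics from nearby points of $S$ to $m_i^-$ lie in $K$. From $m_i^-$ to $m_i$ they follow $\alpha_i$. So the intersection $A$ of $S$ with a small ball around $p_0$ defines a room.

If $\mathcal H^1(S)>0$, countable subadditivity allows us to choose $p_0$ so that all these sets $A$ have positive length. The same applies to the property in (ii). By (L2), it therefore suffices to find, with positive measure, a set $S$ with the relevant property. This is immediate for (i), and for (ii) when $k=1$.

Let $k=2$ or $3$, and suppose that the set $\Lambda$ associated with every $S$ is almost surely null. Let $p$ be joined to $\infty$ by exactly $k$ geodesics. Use them as arms, and take $U$ so small that they are still disjoint after leaving $\overline U$. Then $\Psi(p)=-(D(m_i,\infty))_i$. Lemma 1, applied to the differences $D(m_j,\infty)-D(m_1,\infty)$ for $2\le j\le k$, shows that this vector is not in $\Lambda$. So all such points $p$ lie in countably many $\mathcal H^s$-null level sets. This contradicts (G1). ∎

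### 4.2. Wires, gates and walls

Fix a square $V$ at positive distance from $0$ and $1$. Take finitely many rooms in disjoint squares inside $V$, and connect the ends of their arms according to a planar graph. By (L3), the edges of this graph can be drawn outside these squares as simple paths of finite length, which we call *wires*.

We then choose $g\in\mathcal P$, constant on the square of each room, and weight lengths by $e^g$. In this way the sizes of the rooms and the lengths of the wires can be prescribed with arbitrary accuracy. We always make the wires attached to a room much longer than its size.

A *gate* is an interior point of a geodesic segment $\sigma$, contained in a wire or in an arm, near which $g$ is constant. The points $m_i$ of the rooms are gates. We can place further gates on the wires at approximately prescribed positions.

Let $X$ be the union of the wires, of the sets $K\cup\bigcup_i\alpha_i$, and of a small closed metric ball around each gate that meets the rest only along $\sigma$. By (G2), these balls create no shortcut. An *$X$-geodesic* is a path that minimizes the weighted length among paths in $X$.

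Finally, choose *walls*. These are nonnegative functions $f_n\in\mathcal P$ that vanish on $X$ and tend to infinity locally uniformly on $V\setminus X$. Set $D_n=D^{g+f_n}$.

**Lemma 7.** *(i) Any sequence of paths that start in $X$ and have bounded $D_n$-lengths has a subsequence that converges uniformly to a path in $X$. The weighted length of the limit is at most the lower limit of the lengths. In particular, $D_n$-geodesics between points of the wires or of the interior of $X$ converge, along subsequences, to $X$-geodesics.*

*(ii) If $D_n$-geodesics converge to a path that traverses a gate, then for large $n$ they contain a fixed neighborhood of this gate in $\sigma$.*

*(iii) For large $n$, and for all points $p\in A$ of a room, the $D_n$-geodesics from $p$ to the points $m_i$ are the original $D$-geodesics.*

*The same holds if $g$ is replaced by a uniformly convergent sequence of functions that agree with $g$ near the rooms and gates.*

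*Proof.* (i) We have $D_n\ge cD$, so the Arzelà–Ascoli theorem applies. The cost of leaving a fixed neighborhood of $X$ tends to infinity, and length is lower semicontinuous. For the last assertion, note that paths in $X$ have the same length for all $n$.

(ii) In the ball around the gate, lengths are a constant multiple of $D$-lengths. So short pieces of these geodesics near the gate are $D$-geodesics, and (G2) applies.

(iii) By (i), these geodesics stay in $Q$ for large $n$. In $Q$, the $D_n$-lengths are at least $e^g$ times the $D$-lengths, with equality for the original geodesics. ∎

Below we use this lemma uniformly in the endpoints, which is justified by arguing along subsequences.

## 5. The length of the set of 4-stars

For $\delta>0$, let $S_\delta$ be the set of $4$-stars $p$ whose arms can be chosen so that their endpoints lie in the component of $y$ in $\mathbb S\setminus B(p,\delta)$. Since $\mathbb S$ has no cut point, every $4$-star other than $y$ belongs to some $S_\delta$.

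### 5.1. Finiteness

**Proposition 8.** *For every $\delta>0$, we have $\mathbb M[\mathcal H^1(S_\delta)]<\infty$.*

*Proof.* We first bound the probability of finding a ball with small volume. Under $\mathbb P$, for $u\le1$,
$$\mathbb P\big(\text{some ball of radius }\rho\text{ inside the hull has volume}\le u\rho^4\big)\le Cu^4(1+\rho^{-4}).\tag{4}$$
Indeed, concatenate the contours of the slices. The distance between two points is at most twice the oscillation of the labels between them. So the event in (4) forces an oscillation of at least $\rho/2$ within a time $2u\rho^4$. For a given time interval, the moment bounds of the Brownian snake show that this has probability at most $C_ju^j$, for every $j$. The total duration exceeds $u^{-8}(1\vee\rho^4)$ with probability at most $Cu^4$. A union bound gives (4).

Still under $\mathbb P$, let $E(r,v)$ be the following event. We have $h(x)>2r$, and some $p\in B(x,r)$ with $\mathbf V(B(p,r/2))\le v$ has four arms that reach $C_0$. We claim that
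$$\mathbb P(E(r,v))\le Cr^3\min\{1,(v/r^4)^2\}.\tag{5}$$
Let $N\ge0$ be the largest integer with $2^{-N}\ge2r$, or $N=0$ if there is none. Let $n\le N$ be the largest integer with $h(x)-T_n>2r$. On $E(r,v)$ the event $U_n$ holds, and $H_{T_n}$ contains a ball of radius $r/2$ with volume at most $v$. If $n<N$, we also have $h(x)-T_{n+1}\le2r$, an event of probability at most $\exp(-c4^{N-n})$. The last two conditions depend only on $H_{T_n}$. By regeneration, Proposition 5, (4) and the Cauchy–Schwarz inequality,
$$\mathbb P(E(r,v))\le\sum_{n\le N}C8^{-n}e^{-c4^{N-n}}\,4^{N-n}\min\{1,(v/r^4)^2\}.$$
This proves (5).

We next transfer (5) to the sphere. For $r\le\delta/8$, we claim that
$$\mathbb N\big(\exists p\in S_\delta\cap B(x,r):\mathbf V(B(p,r/2))\le v\big)\le C_\delta\,r^3\min\{1,(v/r^4)^2\}.\tag{6}$$
On this event there is a positive multiple $a$ of $\delta/8$ with $3\delta/8<h(x)-a\le\delta/2$, and the four arms cross $C_a$.

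For fixed $a$, split $[a,a+\delta/8)$ into consecutive intervals whose lengths are proportional to $2^{-j/2}$, $j\ge0$. Let $\tau$ be the first time at which $Z\ge4^{-j}$, where $j$ is the index of the current interval. The process $Z$ stays in $(0,4^{-j})$ throughout the $j$-th interval with conditional probability at most $C\exp(-c\delta2^{j/2})$. This is because it has a fixed chance of dying in every time span $2^{-j}$. Hence
$$\mathbb N[Z_\tau^{-3/2};\tau<\infty]\le C_\delta\,\mathbb N(Z_a>0)\le C_\delta a^{-2}.$$
On the event in (6), $\tau$ is finite and $E(r,v)$ holds in $H_\tau$. Applying (5) with scaling and summing over $a$ gives (6).

Finally, fix $v>0$ and set $r(p)=\sup\{r:\mathbf V(B(p,r))\le v\}$. This tends to $0$ with $v$, uniformly in $p$. Choose disjoint balls $B(p_i,r(p_i))$, with $p_i\in S_\delta$, whose fivefold enlargements cover $S_\delta$. Each of them has volume at least $v$. Therefore
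$$\sum_ir(p_i)\le\frac1v\int\mathbf V(dx')\sum_j2^{-j}\,\mathbf 1\big\{\exists p\in S_\delta\cap B(x',2^{-j}):\mathbf V(B(p,2^{-j-1}))\le v\big\}.$$
For small $v$, only the indices $j$ with $2^{-j}\le\delta/8$ are needed. By (1) and (6), their contribution has $\mathbb M$-integral at most
$$C_\delta\, v^{-1}\sum_j16^{-j}\min\{1,(16^jv)^2\}\le C_\delta.$$
Fatou's lemma completes the proof. ∎

### 5.2. A dense cluster of stars

Let $\omega_1,\dots,\omega_4$ be snake trajectories with reach greater than $120$. Let $\Sigma$ be the space obtained by concatenating them cyclically and applying the definition of $D$. Write $x$ for its deepest point, and $\lambda_i$ for the line that separates $\omega_i$ from $\omega_{i+1}$.

Suppose that these trajectories are four slices of a hull, and that all other slices have reach at most $b$. By (M3), the regions of depth greater than $b$ in the hull and in $\Sigma$ are the same, with the same lengths of paths. Moreover, the hull projects onto $\Sigma$: a point of positive depth lying between $\omega_i$ and $\omega_{i+1}$ is sent to the point of $\lambda_i$ with the same depth. This projection sends lines to lines, so it does not increase the lengths of paths at positive depths.

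**Lemma 9.** *Suppose that the set of $4$-stars has positive length with positive measure. For every $\eta>0$, there are $\eta'\in(0,\eta)$, $C<\infty$ and a set $\mathcal E$ of quadruples, with $\mathbb N^{\otimes4}(\mathcal E)>0$, for which $\Sigma$ has the following properties.*

*(i) $h(x)\ge149$ and $\mathbf V(B(x,2\eta'))\le C$.*

*(ii) There is a set $A\subset B(x,\eta')$ with $\mathcal H^1(A)\ge100\eta'$ such that, if $p\in A$ and $z_i\in B(\lambda_i(121),7)$ for $1\le i\le4$, any geodesics from $p$ to $z_1,\dots,z_4$ are disjoint except at $p$.*

*Proof.* Take $c_0$ from Lemma 6(i), an integer $N\ge10^5/c_0$, and a small number $\lambda>0$. We build a set $X$ as in Section 4.2.

*The cluster.* In this paragraph and the next, lengths are in units of $\lambda$. Place $N^2$ rooms of size about $1$, each with $\mathcal H^1(A)\ge c_0/2$, at the sites of a square grid. Surround each room by a ring with four vertices, named after the cardinal directions, and with sides of length $10$. Join the four arms of the room to these vertices by wires of length $20$. Join facing vertices of neighboring rings by wires of length $100$. Finally, add four terminals. The eastern terminal is joined by wires of length $1000N$ to the eastern vertices of the last column, and similarly for the other directions. This graph is planar.

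Let $p$ belong to the set $A$ of some room. An $X$-geodesic from $p$ to the eastern terminal leaves the room by its eastern arm, and then follows the rings and links of its own row eastwards. Indeed, leaving by another arm costs at least $9$ more, changing rows costs at least $100$ more, and crossing a room or another terminal is never a shortcut. The same holds in the other directions. Outside the room of $p$, these four routes lie in disjoint compact sets.

*The surroundings.* We return to absolute units. Join the four terminals, by *main wires* of length $100$, to the vertices of a ring that surrounds the cluster and has sides of length $20$. Join these vertices by four *antennas* of length $100$ to an outer ring. Place gates on each main wire at distances about $2$ and $50$ from the terminal, and one gate on the outer ring. We use the metric $D_n$ with $n$ large.

Let $A$ now be the union of the $N^2$ sets, and set $\eta'=300N\lambda$. Choose $x$ near the center of one room, and $y$ near the gate of the outer ring. Both range over open sets. Then $A\subset B(x,\eta')$ and $\mathcal H^1(A)\ge c_0N^2\lambda/2\ge100\eta'$. We take $\lambda$ so small that $\eta'<\eta$ and that the cluster has diameter less than $1/100$.

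*The slices.* Choose a rational $a$ such that $h(x)-a\in[150,151]$. The inner ring lies within distance $111$ of $x$, so every line from $C_a$ crosses it. By Lemma 7, this line then passes through the outer gate of one of the main wires.

Each main wire is used in this way. Indeed, the point of the corresponding antenna at distance $160$ from $x$ lies outside $H_a$, and its geodesic to $x$ follows that wire. The four lines issued from the outer gates are still distinct at distance $1$ from $x$. By (M2), exactly four slices on $C_a$ have reach greater than $110$, and their reaches are at least $149$. The points $\lambda_i(121)$ are close to the main wires, at distance between $29$ and $30$ from $x$.

*The geodesics.* Let $p\in A$ and $z_i\in B(\lambda_i(121),7)$. By Lemma 7(i) and (ii), a geodesic from $p$ to $z_i$ passes through the inner gate of the $i$-th main wire, and afterwards stays close to that wire. Before this gate, it stays close to the route described above. In particular it passes through the corresponding gate $m_i$ of the room of $p$. Up to $m_i$ it is the original geodesic, by Lemma 7(iii). So the four geodesics are disjoint except at $p$. They stay at depths greater than $110$ below $C_a$, so property (ii) holds in $\Sigma$.

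By (L1) and (1), this configuration has positive $\mathbb N$-measure for some rational $a$ and some volume bound $C$. By (M1), the set of the resulting quadruples has positive $\mathbb N^{\otimes4}$-measure. ∎

### 5.3. Transplanting the cluster

We work under $\mathbb P$. In the next lemma, excesses and reaches are measured in units of $2^{-n}$. So are the depths $118$ and $120$, which are counted from $C_{T_n}$. A slice on $C_{T_n}$ is *deep* if its reach exceeds $120$. The *outside* consists of $\mathcal F_{T_n}$, the other slices, and the positions of the roots of the deep slices.

**Lemma 10.** *There are $\delta,c>0$ and $\eta\in(0,1)$, and for every $n\ge4$ an event $O_n$ determined by the outside, with $\mathbb P(O_n)\ge c8^{-n}$, on which the following hold.*

*(i) We have $T_2-T_1>\delta$, and there are exactly four deep slices. Four lines $\gamma_1,\dots,\gamma_4$ issued from $C_0$ meet $C_{T_n}$, one in each of the four arcs between the deep slices.*

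*(ii) Every path from $\gamma_i(T_1)$ with excess at most $\eta$, stopped when it first reaches a deep slice, ends at depth at least $118$, on a line that has merged with $\gamma_i$ at depth $120$.*

*Proof.* On $W_n^\theta$, choose four well separated lines $\gamma_i$, as a function of $\mathcal F_{T_n}$. Require that there be exactly one deep slice between each two consecutive lines. Require also that, on each side of each $\gamma_i$, a slice with reach in $[119,120]$ lie between $\gamma_i$ and the next deep slice. By Lemma 2 and (M1), this event has probability at least $c_18^{-n}$. We now remove three exceptional events.

First, $W_n$ implies the analogous event for every intermediate band. Regeneration, Lemma 2 and Proposition 4 therefore give
$$\sum_{k\le n-4}\mathbb P\big(W_n\cap\mathcal G_k(\eta2^{-n})^c\big)\le C8^{-n}\sum_{k\le n-4}(\eta2^{k-n})^c\le C\eta^c8^{-n}.$$
Second, in the same way, $\mathbb P(W_n,\,T_2-T_1\le\delta)\le o_\delta(1)\,8^{-n}$.

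Third, consider the following property of $H_{T_{n-3}}$. Let $\pi$ be a path from $C_{T_{n-3}}$, inside this hull, with excess at most $\eta$. Suppose that it ends at a point $z$ of depth at most $120$, on a boundary line $\lambda$ of a deep slice. Then there is a line $\gamma$ such that:

- every line from $\pi(T_{n-2})$ has merged with $\gamma$ at depth $T_{n-1}$;
- $\lambda$ has merged with $\gamma$ at depth $\min\{h(z)+1,120\}$.

Almost surely, this holds for all small $\eta$. Indeed, a sequence of counterexamples with excess tending to $0$ has a subsequence with a fixed $\lambda$ that converges to a piece of a line $\gamma$. The limiting endpoint lies on both $\gamma$ and $\lambda$, which gives the second assertion. The first follows from (G1) and (G2). By regeneration, the probability that $W_{n-3}$ holds and this property fails is $o_\eta(1)\,8^{-n}$.

For small $\eta$ and $\delta$, the remaining event has probability at least $c_18^{-n}/2$. On this event, take a path as in (ii) and precede it by the part of $\gamma_i$ above depth $T_1$. By (3), the line $\gamma$ given by the third property coincides with $\gamma_i$ after depth $T_{n-1}$. So $\lambda$ has merged with $\gamma_i$ at depth $\min\{h(z)+1,120\}$. The slices with reach in $[119,120]$ prevent this merging before depth $119$. Hence $h(z)\ge118$.

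Thus (i) and (ii) hold with probability at least $c_18^{-n}/2$. They only involve paths in the complement of the deep slices, so by (M3) they define an event determined by the outside. ∎

**Theorem 11.** *Almost surely, the set of all $4$-stars of $\mathbb S$ has zero one-dimensional Hausdorff measure.*

*Proof.* Suppose not. Take $\delta$ and $\eta$ from Lemma 10, and then $\eta'<\eta/2$ and $\mathcal E$ from Lemma 9. Given the outside, on $O_n$, the four rescaled deep slices are independent, with law $\mathbb N$ conditioned on a reach greater than $120$. So they form a quadruple of $\mathcal E$ with a fixed positive probability. We argue on this event, in the units of Lemma 10.

Let $p\in A$, and let $\pi_i$ be any geodesic from $\gamma_i(T_1)$ to $p$. Its excess is at most $\eta$. By Lemma 10(ii), it first reaches a deep slice at a point $z$ of depth at least $118$, on a line that leads to $\gamma_i(121)=\lambda_i(121)$. So $z_i=\pi_i(121)$ is joined to $\lambda_i(121)$, through $z$, by a path of length at most $7$. By projection, the same holds in $\Sigma$. The part of $\pi_i$ from $z_i$ to $p$ stays at depths greater than $120$. So does any geodesic of $\Sigma$ between these points. Hence this part of $\pi_i$ is a geodesic of $\Sigma$.

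Suppose that $\pi_i$ and $\pi_j$, with $i\ne j$, meet before $p$. Following $\pi_i$ and then $\pi_j$ gives another geodesic from $\gamma_i(T_1)$ to $p$. The preceding argument applies to it, and it shares a final segment with $\pi_j$. This contradicts Lemma 9(ii). So $p$ is a $4$-star with arms ending at the points $\gamma_i(T_1)$. Since $T_2-T_1>\delta$, we get $A\subset S_\delta$.

Under $\mathbb N$, a cylinder of perimeter $1$ appears with positive measure, at the first time after $1$ when $Z=1$. Let $\mu$ be the restriction of $\mathcal H^1$ to $S_\delta$, and set $\varepsilon=\eta'2^{-n}$. Define
$$Q_\varepsilon=\{x':\mu(B(x',\varepsilon))\ge100\varepsilon,\ \mathbf V(B(x',2\varepsilon))\le C\varepsilon^4\},\qquad R_\varepsilon=\{p:\mu(B(p,2\varepsilon))\ge100\varepsilon\},$$
with a suitable constant $C$. We have shown that $\mathbb N(x\in Q_\varepsilon)\ge c\varepsilon^3$. By (1), this means that $\mathbb M[\mathbf V(Q_\varepsilon)]\ge c\varepsilon^3$. If $x'\in Q_\varepsilon$, then $B(x',\varepsilon)\subset R_\varepsilon$. Therefore
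$$100\varepsilon\,\mathbf V(Q_\varepsilon)\le\int_{R_\varepsilon}\mathbf V\big(Q_\varepsilon\cap B(p,\varepsilon)\big)\,\mu(dp)\le C\varepsilon^4\mu(R_\varepsilon).$$
So $\mathbb M[\mu(R_\varepsilon)]$ stays bounded below as $n\to\infty$.

On the other hand, $\mu$ is finite by Proposition 8. The density theorem [7, 2.10.18] gives $\limsup_{r\to0}\mu(B(p,r))/r\le2$ for $\mu$-almost every $p$. Hence $\mu(R_\varepsilon)\to0$. By Proposition 8 and dominated convergence, $\mathbb M[\mu(R_\varepsilon)]\to0$. This is a contradiction. ∎

## 6. Geodesic networks

### 6.1. Every network is admissible

**Lemma 12.** *Almost surely, in every network, all vertices other than the source and the sink have degree three.*

*Proof.* By (G3), we only need to exclude a vertex $z$ with two incoming edges $a_1,a_2$ and two outgoing edges $b_1,b_2$. The two routes from the source to $z$ contain a Jordan curve through $a_1$ and $a_2$. The routes from $z$ to the sink do not cross this curve, since they are farther from the source. So we may label the edges so that $a_1$ and $b_2$ lie on opposite sides of the geodesic formed by $a_2$ and $b_1$.

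If such a vertex exists with positive measure, then with positive measure $y$ and $x$ are close to interior points of $a_2$ and $b_1$ respectively. By (G2), the line $\gamma$ from $y$ then follows $a_2$ and $b_1$ near $z$. Also by (G2), a line issued from a point of $a_1$ merges with $\gamma$ exactly at $z$.

Take a rational $a$ slightly smaller than $h(z)$. The second line crosses $C_a$. Indeed, the labels along the ancestral line of its starting point are at least $\ell_z$, and equality would make $z$ the image of a cut point of the tree, contrary to (G1).

The line $\gamma$ meets $C_a$ at the origin of its parametrization. By (M2), $h(z)-a$ is the reach of a slice lying between $\gamma$ and the second line, on the side of $a_1$. Choose an arc $\mathcal I$ of $C_a$ with rational length that starts at the origin, runs on the side of $b_2$, contains the root of the deepest slice, and does not contain the root of the slice just mentioned. Near $z$, the edge $b_2$ runs in the open region below $\mathcal I$.

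Let $d$ be the intrinsic distance of this region, extended to points of $\gamma$. Choose $b$ from a countable dense subset of the region, determined by its slices, close to a point of $b_2$ near $z$. By (G2), every geodesic to $b$ from a point of $\gamma$ slightly above $z$ leaves $\gamma$ at $z$. So $h(z)$ is the largest minimizer of
$$r\longmapsto r+d(\gamma(r),b)$$
on some small rational interval. By (M3), $h(z)$ thus belongs to a countable set determined by the slices rooted in $\mathcal I$. The reaches of the slices rooted outside $\mathcal I$ are independent of these, and have a diffuse law. So the event has measure zero. ∎

**Proposition 13.** *Almost surely, every network is admissible.*

*Proof.* Consider the network from $p$ to $q$. It is finite, planar and without directed cycles, and Lemma 12 gives the first condition.

Suppose that it contains an undirected cycle avoiding $p$ and $q$. Split this cycle into maximal directed paths. At each turning point of the cycle, extend the two adjacent paths slightly along the third edge, up to a point of $M_U$. Here $U$ is a union of small rational squares around the turning points. The extended paths are geodesics, and their lengths are increments of $D(p,\cdot)$. So the alternating sum of these lengths vanishes. A point of the cycle outside $\overline U$ lies on exactly one of them. This contradicts Lemma 1 with $\mathcal N=\{0\}$.

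Now suppose that $p$ has degree at least four. If the edges at $p$ all lie in distinct components of the network minus $\{p,q\}$, then $q$ also has degree at least four. This is impossible by (G3), since $11-8-4<0$. So two edges at $p$ are connected by a simple path in the network minus $\{p,q\}$.

Let $U$ be a union of small rational squares around $p$ and the turning points of this path. Choose $m_1,m_2\in M_U$ on the two edges, close to $p$. As above,
$$D_U(p,m_1)-D_U(p,m_2)$$
equals a signed sum of distances that satisfies the assumption of Lemma 1. But $p$ is a $4$-star, so this number belongs to
$$\mathcal N=\{D_U(p',m_1)-D_U(p',m_2):p'\text{ is a 4-star in the component of }U\text{ containing }m_1\}.$$
This set is determined by $D_U$. It is the image of an $\mathcal H^1$-null set under a locally Lipschitz function, by Theorem 11, and so it is Lebesgue null. This contradicts Lemma 1. The same argument applies to $q$. ∎

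### 6.2. Every admissible graph is a network

**Proposition 14.** *Let $G$ be admissible. Almost surely, for every nonempty open set $O$, the set of pairs in $O\times O$ with network $G$ is nonempty and has dimension at least $11-2I-2J+T$.*

*Proof.* By Lemma 6(ii), we can find an $I$-room and a $J$-room, with exponents $s$ and $s'$ equal or arbitrarily close to $6-2I$ and $6-2J$. We use primes for the objects attached to the second room. Both rooms are given size about $1$.

*The design.* Draw $G$ with wires, with the two rooms in place of the source and the sink. Assign heights to the vertices, starting from $0$ at the source and increasing by at least $1000$ along each edge. Give each wire a length close to the corresponding difference of heights, and put a gate in its middle. Write $n_i$ for the middle gate that follows $m_i$, and $n'_j$ for the one that precedes $m'_j$.

On each of the $I+J$ pieces of wire between $m_i$ and $n_i$, or between $n'_j$ and $m'_j$, add to $g$ a multiple of a bump function supported away from the rooms and gates. Let $t$ be the vector of the coefficients. It ranges over a compact box, chosen so that the length of each piece varies by $10$ in both directions.

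All directed routes from the source to the sink have nearly the same length. Any other simple route uses an edge backwards, and is longer by at least $1000$. We now add walls. By Lemma 7, for large $n$ and uniformly in $t$, every geodesic from $A$ to $A'$ passes through the gates of a directed route. Moreover, geodesics between consecutive gates stay close to the corresponding pieces of wire, and so are affected only by their own bump. We fix such an $n$, and write $D$ for the resulting metric.

*Making all routes tie.* Since $G\setminus\{p,q\}$ is a forest, there is a function $\Phi$ on the middle gates whose increment between consecutive gates is their distance. We choose it close to the assigned heights. Set
$$a_i=D(m_i,n_i)-\Phi(n_i),\qquad b_j=\Phi(n'_j)+D(n'_j,m'_j).$$
For $p\in A$ and $q\in A'$, a route that starts with arm $i$ and ends with arm $j$ has length
$$\big(D(p,m_i)+a_i\big)+\big(b_j+D(m'_j,q)\big).$$
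Let $w\in\mathbb R^T/\mathbb R$. View $w$ as a vector indexed by the arms of either room, constant on each of the $T$ components. If
$$\Psi(p)=w-a\qquad\text{and}\qquad\Psi'(q)=-w-b,\tag{7}$$
then all directed routes have the same length, and so all of them are geodesics.

In that case the network from $p$ to $q$ is $G$. Indeed, inside the rooms the geodesics are unique and disjoint, by Lemma 7(iii). For almost every $t$, the geodesics between consecutive gates are unique, by (G2) and (L1). At each vertex of $G$, the two relevant geodesics share a segment at their common gate, and therefore form a tripod. Pieces that correspond to disjoint parts of $G$ are disjoint.

*The dimension.* Each $a_i$ and each $b_j$ is a Lipschitz function of its own coordinate of $t$. The $a_i$ cover $[-5,5]$, and the $b_j$ cover an interval of length $10$ centered at the height of the sink. The sets $\Lambda$ and $\Lambda'$ of Lemma 6 have positive measure, and they lie near the origin because the rooms have size about $1$. By Fubini's theorem, for a set of $(a,b)$ with positive measure, the set of $w$ such that
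$$w-a\in\Lambda\qquad\text{and}\qquad-w-b\in\Lambda'$$
has positive measure. For $T=1$, this simply means that the two conditions hold. The corresponding set of $t$ also has positive measure, since Lipschitz maps preserve null sets.

For such $t$ and $w$, the pairs satisfying (7) form the product of a set with positive $\mathcal H^s$-measure and a set with positive $\mathcal H^{s'}$-measure. This product has dimension at least $s+s'$ [11]. Since $w$ is a Lipschitz function of $p$, Eilenberg's inequality [7, 2.10.25] shows that the union over $w$ has dimension at least $s+s'+T-1$.

Because of the walls, these pairs satisfy $D(p,q)<D(p,\partial V)$, so their networks are determined by $D_V$. By (L1) and (L2), almost surely every open set contains such a family of pairs. Letting $s$ and $s'$ increase along a sequence gives the bound $(6-2I)+(6-2J)+T-1$. ∎

### 6.3. The main theorem

**Theorem 15.** *Almost surely, a directed graph is the geodesic network between two distinct points of the Brownian sphere if and only if it is admissible. Up to reversal there are exactly $27$ such graphs. Moreover, for every admissible graph $G$ and every nonempty open set $O$,*
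$$\dim_H\{(p,q)\in O\times O:\text{ the network from }p\text{ to }q\text{ is }G\}=11-2I-2J+T.$$

*Proof.* The first assertion and the lower bound follow from Propositions 13 and 14. A component of $G\setminus\{p,q\}$ with $j$ edges at $q$ is a tree with $j-1$ vertices of out-degree two. So $K=J-T$ in (G3), which gives the upper bound. The graphs are counted in the appendix. ∎

## Appendix

We count admissible graphs up to reversal, recovering the list of [5]. Each component of $G\setminus\{p,q\}$ is a binary tree whose leaves are *inputs* (at $p$) or *outputs* (at $q$). Each internal vertex has at least one incoming and one outgoing edge. Planarity means that the tree can be drawn with its inputs consecutive. A pair of leaves attached to the same vertex is called a cherry. A cherry is *mixed* if it has one leaf of each kind.

Suppose first that $T=1$. There is one tree for each of $(I,J)=(1,1),(1,2),(1,3)$. For $(2,2)$ there are two, according to whether the cherries are mixed or not.

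For $(2,3)$, the tree has two cherries and a middle leaf. There is one graph in which the inputs form a cherry, two with exactly one mixed cherry, and two with two mixed cherries. The total is five.

For $(3,3)$, the tree has either two cherries and two middle leaves, or three cherries. In the first case, up to reversal, there are three graphs with no mixed cherry, three with one, and four with two. In the second case, planarity forbids three mixed cherries, and a single graph remains. The total is eleven. So there are $21$ graphs with $T=1$.

For $T=2$, the components have types $(1,1)+(1,1)$, $(1,1)+(1,2)$, $(1,1)+(2,2)$ in two ways, or $(1,2)+(2,1)$. This gives five graphs. For $T=3$ there is one. The total is $21+5+1=27$.
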